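# Gorenstein rings of countable Cohen–Macaulay type are hypersurfaces

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Let $(R,\mathfrak m,k)$ be a commutative noetherian local ring of dimension $d$. Maximal Cohen–Macaulay (MCM) modules are assumed finitely generated. The ring has *finite* (*countable*) *CM type* if it has finitely (at most countably) many indecomposable MCM modules up to isomorphism. It is a *hypersurface* if its completion is a regular local ring modulo a principal ideal.

Herzog [He] proved in 1978 that Gorenstein rings of finite CM type are hypersurfaces. A long-standing conjecture, discussed for example in [St], says that **the same holds for countable CM type** when $k$ is uncountable. Herzog's proof bounds the Betti numbers of $k$ using a finite list of modules, and a countable list gives no such bound.

### Previous results

These are the best results known to me. I could not search the literature, and the references are from memory.

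* Knörrer [Kn] and Buchweitz–Greuel–Schreyer [BGS] classified complete hypersurfaces of finite and countable CM type over uncountable algebraically closed fields of characteristic $\ne2$.
* For complete intersections, the conjecture follows from the realization of support varieties [AI, Be].
* For standard graded rings, Stone [St] proved it in dimension one. Faenzi and Pons-Llopis [FP] determined the graded representation type of reduced arithmetically CM projective schemes.
* Huneke and Leuschke [HL] showed that, for excellent CM rings with $k$ uncountable, countable CM type forces the singular locus to have dimension at most one. They asked whether an isolated singularity of countable CM type has finite CM type.
* The second Brauer–Thrall conjecture for MCM modules is known for isolated hypersurface singularities (Dieterich [Di]) and in various low-dimensional cases; see [LW].

### New results

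**Theorem.** *Let $R$ be a Gorenstein local ring with infinite residue field $k$, and suppose that $R$ is not a hypersurface. Then, for infinitely many integers $e$, there are at least $|k|$ pairwise non-isomorphic indecomposable MCM modules of multiplicity $e$ that are free on the punctured spectrum.*

There is no assumption on dimension, characteristic, grading, completeness or the singular locus. The conjecture follows at once.

**Corollary A.** *A Gorenstein local ring of countable CM type with uncountable residue field is a hypersurface.*

Uncountability is necessary, as $\mathbb Q[x,y]/(x^2,y^2)$ shows.

**Corollary B.** *Let $R$ be complete, equicharacteristic and Gorenstein, with $d\geq1$ and $k$ algebraically closed of characteristic $\neq2$.*

1. *Suppose $k$ is uncountable. Then $R$ has countably infinite CM type if and only if $R\cong k[[x_0,\dots,x_d]]/(g+x_2^2+\dots+x_d^2)$, with $g=x_1^2$ (type $A_\infty$) or $g=x_0x_1^2$ (type $D_\infty$). In particular, the Huneke–Leuschke question has a positive answer for $R$.*
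2. *(Second Brauer–Thrall conjecture.) If $R$ is an isolated singularity of infinite CM type, then infinitely many multiplicities are each attained by infinitely many indecomposable MCM modules.*

*Proof.* For hypersurfaces, the classification in (1) is that of [BGS] (see [LW, Thm. 14.16]), and (2) is Dieterich's theorem. The Theorem covers all other rings. Neither $A_\infty$ nor $D_\infty$ is an isolated singularity. ∎

I do not settle the last two questions for non-Gorenstein rings.

### The method

Puninski [Pu] studies the $A_\infty$ curve through the interval of pp-formulas below the annihilator formula $vx=0$. He computes this interval using free realizations.

Our argument can be phrased in similar terms. We work in the stable category with formulas $vf=0$, and let $f$ vary in a vector space. Below each formula lie intervals that a fixed object can open only for special $f$. A nontrivial interval is opened by the free realization of its top formula, so generic nontriviality forces many objects. We prove nontriviality by duality when $d\neq2$ and by a parity argument when $d=2$.

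## 2. Preliminaries

From now on $R$ satisfies the hypotheses of the Theorem. Put $\mathsf D=D^b(\operatorname{mod}R)$ and $\mathsf T=\mathsf D/\operatorname{perf}R$. Write $(X,Y)=\operatorname{Hom}_{\mathsf T}(X,Y)$ and
$$E^n=\operatorname{Hom}_{\mathsf D}(k,k[n]),\qquad S^n=(k,k[n]),\qquad \beta_n=\dim_kE^n .$$
Both $E$ and $S$ are graded $k$-algebras under composition, and $\beta_n=0$ for $n<0$. We use three standard facts.

**(F1)** [Bu, §4.4] The category $\mathsf T$ is equivalent to the stable category of MCM modules.

Thus each $X$ is represented by an MCM module $M$ without free summands. The space $(X,k)=\operatorname{Hom}_R(M,k)$ has dimension $\mu(M)$, the minimal number of generators. In particular, $X\neq0$ implies $(X,k[j])\ne0$ for every $j$. If $X$ is built from shifts of $k$ by cones, localization shows that $M$ is free on the punctured spectrum.

**(F2)** [Bu, §6.2] There is a natural long exact sequence
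$$\cdots\to H^n\big(Y\otimes^{\mathbf L}\mathbf R\mathrm{Hom}(X,R)\big)\to\operatorname{Hom}_{\mathsf D}(X,Y[n])\to(X,Y[n])\to\cdots,$$
whose first map is evaluation. If $X$ has finite length homology, local duality identifies the first term naturally with the Matlis dual of $\operatorname{Hom}_{\mathsf D}(Y,X[d-n])$.

**(F3)** [Av, §§7, 10], [Ha] The algebra $E$ is the enveloping algebra of a graded Lie algebra $\pi=\bigoplus_{i\ge1}\pi^i$. For its Poincaré–Birkhoff–Witt filtration,
$$\operatorname{gr}E=\operatorname{Sym}(\pi^{\rm even})\otimes\textstyle\bigwedge(\pi^{\rm odd}).$$
The embedding dimension of $R$ is $\dim\pi^1$, and the number of relations in a minimal Cohen presentation of $\widehat R$ is $\dim\pi^2$. If $R$ is a complete intersection, then $\pi^{\geq3}=0$, so $\pi^2$ is central. Otherwise every $\pi^i$ is nonzero.

Since $R$ is not a hypersurface, we can fix linearly independent $z,w\in\pi^2$.

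**Lemma 1.**

(a) *Multiplication by $z$ on either side of $E$ is injective. For $r\ge1$, left multiplication by $w$ on $E/Ez^r$ and right multiplication by $w$ on $E/z^rE$ are injective.*

*If $R$ is not a complete intersection, then also:*

(b) *For each $t\geq 1$ there is a subspace $L_t\subseteq E^{4t}$ of dimension $t+1$ whose nonzero elements act injectively from the left on $E$ and on every $E/Ez^r$. This remains true after extending scalars to $\bar k$.*

(c) *The sequence $\beta_n$ is nondecreasing, and $\beta_n-\beta_{n-1}\to\infty$ along even $n$.*

*Proof.* The element $z$ is a polynomial variable in $\operatorname{gr}E$. Hence both $E/Ez^r$ and $E/z^rE$ have associated graded module $\operatorname{gr}E/(z^r)$. This module is free over $k[w]$, which gives (a).

For (b), choose $0\neq\zeta\in\pi^4$ and let $L_t$ be spanned by the elements $\zeta^iw^{2(t-i)}$, $0\le i\le t$. The leading term of a nonzero element of $L_t$ is a nonzero polynomial in $\zeta,w$. Both $\operatorname{gr}E$ and $\operatorname{gr}E/(z^r)$ are free over $k[\zeta,w]$. The same argument applies over $\bar k$.

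For (c), the series $\sum\beta_ns^n$ is the Hilbert series of $\operatorname{gr}E$. Multiplying by $1-s=(1-s^2)/(1+s)$ removes one generator of degree 1 and one of degree 2. The remaining series is coefficientwise at least $1/((1-s^2)(1-s^4))$. ∎

Splittings like the following were obtained under depth hypotheses by Benson–Carlson [BC] and Avramov–Veliche [AV].

**Lemma 2.** *The map $E\to S$ is injective, and*
$$\dim S^n=\beta_n+\beta_{d-1-n}.\tag{1}$$
*In particular, $S^n=E^n$ for $n\ge d$. There are degree-preserving retractions $\rho,\rho':S\to E$ that are left and right $E$-linear, respectively.*

*Proof.* By (F2), the kernel of $E\to S$ is an ideal concentrated in degrees at most $d$. It vanishes because $z$ acts injectively.

Put $W=S/E$. Now (F2) gives $W^n\cong(E^{d-1-n})^*$, which proves (1). By naturality, right multiplication by $z^r$ on $W$ is dual to left multiplication by $z^r$ on $E$. It is therefore surjective. The snake lemma gives an exact sequence of left $E$-modules, up to a degree shift,
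$$\ker(W\xrightarrow{\cdot z^r}W)\to E/Ez^r\to S/Sz^r\to0 .$$
The first module is bounded above, and $w$ acts injectively on the second. So the first map is zero.

We obtain compatible left linear maps $S\to S/Sz^r\cong E/Ez^r$. In each degree, $E/Ez^r$ equals $E$ for large $r$. The limit of these maps is $\rho$. Interchanging left and right gives $\rho'$. ∎

## 3. The interval lemma

Let $U,V$ be finite direct sums of shifts of $k$. Then $H=(U,V)$ is a finite-dimensional $k$-vector space, which we give the Zariski topology. For each $f\in H$, choose a triangle
$$C_f\xrightarrow{p}U\xrightarrow{f}V\xrightarrow{i}C_f[1].\tag{2}$$

Regard a map $v:V\to Y$ as a point of $Y$. The pointed object $(C_f[1],i)$ freely realizes the formula $vf=0$, since every such $v$ factors through $i$. For $h\in H$, consider the interval between
$$vf=0\qquad\text{and}\qquad (vf=0)\wedge\exists v'\,(vh=v'f).$$
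The next lemma says that these intervals collapse for some $f$ when there are few objects.

**Lemma 3.** *Let $O\subseteq H$ be nonempty and open. Suppose the $C_f$ with $f\in O$ represent fewer than $|k|$ isomorphism classes in $\mathsf T$. Then some $f\in O$ satisfies*
$$ihp=0\quad\text{in $\mathsf T$ for all }h\in H.\tag{3}$$
*Moreover,*
$$\dim(U,V)\le\dim(U,U)+\dim(V,V)+\dim(V,U[1]).\tag{4}$$

*Proof.* Let $Y$ run through representatives of the objects $C_f[1]$, $f\in O$. The modules $(V,Y)$ and $(U,Y)$ are killed by $\mathfrak m$ and are finite-dimensional over $k$. Precomposition $h^*:(V,Y)\to(U,Y)$ depends linearly on $h$. Let $O_Y\subseteq H$ be the nonempty open set where its rank is maximal.

Fewer than $|k|$ nonzero polynomials over $k$ have a common non-root. Indeed, specialize the variables one at a time, keeping all the polynomials nonzero. At each step, each polynomial excludes only finitely many values.

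We may therefore choose $f\in O\cap\bigcap_YO_Y$. In particular, $f^*$ has maximal rank for $Y=C_f[1]$.

For this $Y$, we claim that $h^*(i)\in\operatorname{im}f^*$ for every $h$. This is the classical argument for linear spaces of matrices. Choose $v_1,\dots,v_r$ whose images under $f^*$ form a basis of $\operatorname{im}f^*$. If the claim fails for $h$, then
$$(f+\lambda h)^*v_1,\ \dots,\ (f+\lambda h)^*v_r,\ h^*i$$
are independent for all but finitely many $\lambda\in k$. Since $(f+\lambda h)^*i=\lambda h^*i$, this contradicts maximality.

Thus $iH\subseteq(V,C_f[1])f$, and $fp=0$ gives (3). The kernel of $h\mapsto ih$ is $f\circ(U,U)$, so
$$\dim H\le\dim(U,U)+\dim(V,C_f[1]).$$
Applying $(V,-)$ to (2) bounds the last term by $\dim(V,V)+\dim(V,U[1])$. ∎

## 4. A parity lemma in dimension two

When $d=2$, formula (1) gives $\dim(U,V)=\dim(V,U[1])$, so (4) says nothing. We will instead contradict (3), using a trace pairing modelled on Mukai's symplectic form for sheaves on surfaces.

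For $C\in\mathsf D$, put
$$N(C)=\ker\big(\operatorname{Hom}_{\mathsf D}(C,C[1])\to(C,C[1])\big).$$

**Lemma 4.** *Let $d=2$, and let $C$ have finite length homology. If $\mathfrak mN(C)=0$, then $\dim_kN(C)$ is even.*

*Proof.* Let $(F,\delta)$ be a bounded above resolution of $C$ by finitely generated free modules. Let $A=\operatorname{Hom}_R(F,F)$, with differential $\partial$. Let $B=F\otimes F^*\subseteq A$ be the dg ideal of maps with finitely many nonzero components. By (F2),
$$N(C)=\operatorname{im}(H^1B\to H^1A).$$
For $q\in B^0$ put $\operatorname{str}q=\sum_j(-1)^j\operatorname{tr}(q|F^j)$. This vanishes on boundaries. The pairing $\operatorname{str}(qa)$ identifies $A^n$ with $\operatorname{Hom}_R(B^{-n},R)$, compatibly with the differentials up to sign.

*Step 1: a bilinear form.* Choose a system of parameters $x,y$ annihilating $\operatorname{End}_{\mathsf D}(C)$. Put $\Lambda=R/(x,y)$, and let bars denote reduction modulo $(x,y)$.

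The sequence $x,y$ is regular on the terms of $A$ and $B$. Both elements act null-homotopically on $F$, hence on $A$, $B$ and their reductions modulo $x$. Reducing first modulo $x$ and then modulo $y$, the long exact sequences show that:

* the reduction map $H^1A\to H^1\bar A$ is injective;
* the composite connecting map $H^{-1}\bar B\to H^1B$ is surjective.

Put $G=H^{-1}\bar B$. Since $\Lambda$ is self-injective, $H^1\bar A\cong\operatorname{Hom}_\Lambda(G,\Lambda)$. The composite
$$\theta:G\twoheadrightarrow H^1B\to H^1A\hookrightarrow\operatorname{Hom}_\Lambda(G,\Lambda)$$
has image isomorphic to $N(C)$.

It suffices to show that $\theta(g)(g)=0$ for all $g$. Then $G/\ker\theta\cong N(C)$ carries a nondegenerate alternating form with values in $\operatorname{soc}\Lambda\cong k$, so its dimension is even.

*Step 2: the form is alternating.* Represent $g$ by $u\in B^{-1}$, and write
$$\partial u=yb-xc,\qquad\partial b=xa,\qquad b,c\in B^0,\quad a\in B^1.$$
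The connecting map sends $g$ to $[a]$. We must show that $\operatorname{str}(ua)\in(x,y)$.

From $\operatorname{str}\partial(ub)=0$ we get
$$x\operatorname{str}(ua)=y\operatorname{str}(b^2)-x\operatorname{str}(bc).$$
Hence $\operatorname{str}(b^2)\in xR$. Cancelling $x$ gives
$$\operatorname{str}(ua)\equiv-\operatorname{str}(bc)\pmod{(x,y)}.\tag{5}$$

For $q\in B^0$, define $\sigma(q)$ by the expansion in $R[[s]]$
$$\prod_j\det(1+sq\,|\,F^j)^{(-1)^j}=1+s\operatorname{str}q+s^2\sigma(q)+\cdots.$$
Then $\sigma$ is a quadratic form, and
$$\sigma(q+q')-\sigma(q)-\sigma(q')=\operatorname{str}q\,\operatorname{str}q'-\operatorname{str}(qq').$$
This is a polynomial identity over $\mathbb Z$ in the matrix entries. It can therefore be checked over $\mathbb Q$, using $2\sigma(q)=(\operatorname{str}q)^2-\operatorname{str}(q^2)$.

Since $\delta^2=0$, we have $1+s\,\partial u=(1+su\delta)(1+s\delta u)$. The determinant of the first factor on $F^j$ equals that of the second on $F^{j+1}$. So the alternating product for $q=\partial u$ is $1$. Its linear and quadratic terms give
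$$y\operatorname{str}b=x\operatorname{str}c,\qquad y^2\sigma(b)+x^2\sigma(c)=xy\big(\operatorname{str}b\,\operatorname{str}c-\operatorname{str}(bc)\big).$$
The first equation gives $\operatorname{str}b\in xR$. Since $(x^2,y^2):xy=(x,y)$, the second then gives $\operatorname{str}(bc)\in(x,y)$. Now (5) finishes the proof. ∎

## 5. Families of non-isomorphic objects

**Proposition 5.** *Suppose $R$ is not a complete intersection. Put $U=k^a$ and $V=k^a[n]$, where*

* *$a=1$ and $n$ is even and sufficiently large, if $d\le1$;*
* *$a=2$ and $n=2$, if $d=2$;*
* *$a=1$ and $n$ is even and sufficiently negative, if $d\ge3$.*

*For every nonempty open $O\subseteq H=(U,V)$, the objects $C_f$ with $f\in O$ represent at least $|k|$ isomorphism classes in $\mathsf T$.*

*Proof for $d\ne2$.* Otherwise (4) gives
$$\dim S^n-\dim S^{1-n}\le2\dim S^0 .$$
We compute the left side by (1). If $d\le1$, it is
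$$\beta_n-\beta_{n+d-2}\ge\beta_n-\beta_{n-1}.$$
If $d\ge3$ and $n=-m$, it is
$$\beta_{m+d-1}-\beta_{m+1}\ge\beta_{m+2}-\beta_{m+1}.$$
By Lemma 1(c), each exceeds $2\dim S^0$ once $|n|$ is large.

*Proof for $d=2$.* Here $H=M_2(E^2)=\operatorname{Hom}_{\mathsf D}(U,V)$, so we take the triangles (2) in $\mathsf D$. Note that
$$\operatorname{Hom}_{\mathsf D}(V,U[1])=0.\tag{6}$$
Write $C=C_f$ and
$$K_f=\{ihp:h\in H\}\subseteq\operatorname{Hom}_{\mathsf D}(C,C[1]).$$
This is a quotient of $H$, hence a $k$-vector space.

*Claim 1: $\dim K_f$ is odd for all $f$ in a nonempty open set.*

Suppose $ihp=0$ in $\mathsf D$. Then $ih=gf$ for some $g:V\to C[1]$. By (6), $g=i\gamma$ for some $\gamma\in\operatorname{End}_{\mathsf D}(V)$. Hence $h-\gamma f=f\alpha$ for some $\alpha\in\operatorname{End}_{\mathsf D}(U)$. Conversely, every $h=f\alpha+\gamma f$ has $ihp=0$. So $K_f$ is the cokernel of
$$M_2(k)\oplus M_2(k)\to H,\qquad(\alpha,\gamma)\mapsto f\alpha-\gamma f.$$

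The kernel always contains the line spanned by $(1,1)$. It equals that line when
$$f=\begin{pmatrix}e_1&e_2\\e_3&0\end{pmatrix}$$
with $e_1,e_2,e_3\in E^2$ independent, as comparison of coefficients shows. Such elements exist because $\dim\pi^1\ge2$ and $\dim\pi^2\ge2$. Thus $\dim K_f=4\beta_2-7$ on a nonempty open set.

*Claim 2: $N(C)\subseteq K_f$ for every $f$.*

We first show that a map $g:C\to k[j]$ that vanishes in $\mathsf T$ also vanishes in $\mathsf D$. Since $E\to S$ is injective, $g\circ i[-1]=0$ in $\mathsf D$. So $g=up$ for a row $u$ over $E$. Vanishing in $\mathsf T$ gives $u=sf$ for a row $s$ over $S$. By Lemma 2, $u=\rho'(s)f$, so $g=0$. The dual argument, using $\rho$, proves the same for maps $k[j]\to C$.

Now let $\varphi\in N(C)$. By the preceding paragraph, $p[1]\circ\varphi=0$ and $\varphi\circ i[-1]=0$ in $\mathsf D$. The first equation gives $\varphi=i\psi$ with $\psi:C\to V$. The second shows that $\psi\circ i[-1]$ factors through $f$, so it vanishes by (6). Hence $\psi=hp$ for some $h$, and $\varphi\in K_f$.

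Suppose the proposition fails for $O$. Shrink $O$ so that Claim 1 holds on it. Lemma 3 gives $f\in O$ with $K_f\subseteq N(C_f)$. By Claim 2, $N(C_f)=K_f$ is then a $k$-vector space of odd dimension. This contradicts Lemma 4. ∎

## 6. Proof of the Theorem

For an MCM module $M$, the multiplicity satisfies $\mu(M)\le e(M)\le e(R)\mu(M)$. By the pigeonhole principle, it suffices to prove the following for every $t\geq1$.

> $(*)$ For some integer $b$, there are at least $|k|$ non-isomorphic indecomposable MCM modules $M$, free on the punctured spectrum, with $t<\mu(M)\le b$.

For $f:k^a\to k^a[n]$, triangle (2) gives exact sequences
$$(S^{l-n})^a\xrightarrow{\cdot f}(S^l)^a\to(C_f,k[l])\to(S^{l+1-n})^a\xrightarrow{\cdot f}(S^{l+1})^a.\tag{7}$$
They are compatible with left multiplication by elements of $E$ of even degree.

### Case 1: $R$ is not a complete intersection

Take $a,n,H$ from Proposition 5 and $L_t$ from Lemma 1.

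**Lemma 6.** *There are an integer $j$ and a nonempty open $O\subseteq H$ such that, for $f\in O$, every nonzero $q\in L_t$ acts injectively as a map*
$$(C_f,k[j])\to(C_f,k[j+4t]).$$

*Proof.* Suppose $d\ge3$, so $n<0$. For $l\ge d$ and $u\in S^{l-n}=E^{l-n}$, we have $uf\in S^l=E^l$. Hence
$$uf=\rho(uf)=u\rho(f)=0,$$
because $\rho(f)\in E^n=0$. Thus (7) becomes
$$0\to E^l\to(C_f,k[l])\to E^{l+1-n}\to0 .$$
By Lemma 1(b), we can take $j=d$ and $O=H$.

Suppose $d\le2$, and put $j=n+d$. For $l\ge j$, each $S$ in (7) may be replaced by $E$. Let $f_0=z^{n/2}I_a$. On an open neighbourhood of $f_0$, the last map of (7) is injective for $l=j$. On that neighbourhood,
$$(C_f,k[j])=(E^j)^a/(E^{j-n})^af,$$
and the analogous quotient in degree $j+4t$ embeds in $(C_f,k[j+4t])$.

Extend scalars to $\bar k$. For nonzero $q\in L_t$, consider
$$(E^j)^a\oplus(E^{j+4t-n})^a\to(E^{j+4t})^a,\qquad(v,v')\mapsto qv-v'f .$$
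Its kernel contains the subspace
$$\{(v_0f,qv_0):v_0\in(E^{j-n})^a\},$$
which has dimension $a\beta_{j-n}$. If the kernel equals this subspace, then $q$ acts injectively between the two quotients above. By Lemma 1, equality holds at $f=f_0$ for every nonzero $q$.

The pairs $([q],f)$ for which the kernel is larger form a closed subset of $\mathbb P(L_t)\times H$, defined over $k$. Its projection to $H$ is closed and misses $f_0$. Removing this projection from our neighbourhood gives $O$. ∎

For $f\in O$, let $M_f$ be an MCM module without free summands representing $C_f[-j-4t]$. These modules are free on the punctured spectrum. By Proposition 5, they represent at least $|k|$ isomorphism classes. By (7), the numbers
$$\mu(M_f)=\dim(C_f,k[j+4t])$$
have a common upper bound $b$.

Let $M'$ be a nonzero direct summand of $M_f$. Then $Y=M'[j+4t]$ is a nonzero summand of $C_f$ in $\mathsf T$. By (F1), there is a nonzero $v\in(Y,k[j])$. By Lemma 6, the map $q\mapsto qv$ embeds $L_t$ in
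$$(Y,k[j+4t])=(M',k).$$
Hence $t<\mu(M')\le b$.

Each $M_f$ is a sum of at most $b$ indecomposables. If fewer than $|k|$ indecomposables occurred, there would be fewer than $|k|$ such sums. This proves $(*)$.

### Case 2: $R$ is a complete intersection

This is a version of the usual support variety argument. The elements $z,w$ are now central.

For $\lambda\in k$, put $z_\lambda=z-\lambda w$ and $f=z_\lambda^{t+1}$, of degree $n=2t+2$. Fix an even $j\ge n+d$. Lemma 1(a) applies to the pair $z_\lambda,w$, so (7) gives
$$\bigoplus_{l\ge j}(C_f,k[l])=(E/Ez_\lambda^{t+1})^{\ge j}.$$
On this module $w$ acts injectively and $z_\lambda^{t+1}$ acts as zero. By (F3), $z_\lambda^t$ does not kill the class of $w^{j/2}$.

Represent $C_f[-j-2t]$ by an MCM module without free summands, and decompose it into indecomposables. For some summand $M_\lambda$, the object $Y_\lambda=M_\lambda[j+2t]$ has an element $v\in(Y_\lambda,k[j])$ with $z_\lambda^tv\ne0$.

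The elements $z_\lambda^iw^{t-i}v$, $0\le i\le t$, are linearly independent. Indeed, in a nontrivial relation, let $i$ be the least index with nonzero coefficient. Multiplying by $z_\lambda^{t-i}$ gives $w^{t-i}z_\lambda^tv=0$, which is impossible. Therefore
$$t<\mu(M_\lambda)\le\beta_{j+2t}.$$

On the nonzero module $\bigoplus_{l\ge j}(Y_\lambda,k[l])$, the operator $z-\lambda w$ is nilpotent and $w$ is injective. Since these operators commute, $z-\lambda'w$ is not nilpotent for $\lambda'\neq\lambda$. So $M_\lambda$ determines $\lambda$. The $M_\lambda$ are free on the punctured spectrum by (F1). This proves $(*)$ and the Theorem. ∎
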